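# Minimax estimation of Markov random field distributions in polynomial time

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper gives a polynomial-time estimator of the joint distribution of a discrete Markov random field whose risk has minimax order at every temperature. Suppose that a model has $p$ interaction terms of bounded order, that at most $d$ of them involve any one site, and that their total strength at each site (the width) is bounded. The expected Kullback–Leibler loss from $N$ independent observations is then $O(p/N)$ once $N$ exceeds a constant multiple of $\max(p,d^2)$. In particular, $O(n^2/\varepsilon^2)$ observations suffice to estimate any $n$-site Ising model of bounded width to within $\varepsilon$ in total variation, and $O(n/\varepsilon^2)$ suffice on a given graph of bounded degree. Both orders are optimal. The analysis rests on random concliques, which are sets of sites whose values are exactly independent and uniform, and it needs no mixing condition. Under a standard cryptographic assumption, no polynomial-time estimator has uniformly small risk when the width is unrestricted.

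## 1. Introduction

A Markov random field (MRF) is specified by one conditional distribution for each site, and these can be fitted by regression without computing a normalizing constant. Often, however, the object of interest is the joint distribution. Under strong dependence, accurate conditional distributions need not produce an accurate joint one.

Let $\mathcal S$ be a known family of $p$ nonempty subsets of $\{1,\dots,n\}$, each with at most $t$ elements, and write $x_S=\prod_{i\in S}x_i$. We consider the models

$$
\mu_\theta(x)\propto e^{H_\theta(x)},\qquad H_\theta(x)=\sum_{S\in\mathcal S}\theta_Sx_S,\qquad x\in\{-1,1\}^n. \tag{1.1}
$$

Ising models are the case $t=2$. Let $d_i$ be the number of sets containing $i$, and let $d=\max_i d_i$. Sites with $d_i=0$ play no role and are discarded. Define the $d_i$-dimensional vectors $\boldsymbol\theta_i=(\theta_S)_{S\ni i}$ and $\phi_i(x)=(x_{S\setminus\{i\}})_{S\ni i}$. For $X\sim\mu_\theta$,

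$$
P(X_i=x_i\mid X_j=x_j,\ j\ne i)=\frac{e^{x_ih_i(x)}}{2\cosh h_i(x)},\qquad h_i=\boldsymbol\theta_i\cdot\phi_i. \tag{1.2}
$$

The *width* of the model is $\max_i\|\boldsymbol\theta_i\|_1$. For $\lambda\ge1$, let $\Theta_\lambda$ be the set of parameters of width at most $\lambda$. Bounded width allows phase coexistence, frustration and exponentially slow mixing.

The problem is to estimate $\mu_\theta$ in total variation (TV) from $N$ independent observations. Devroye, Mehrabian and Reddad [10] showed that the minimax risk for Ising models on a given graph has order $\min\{1,(p/N)^{1/2}\}$. Their estimator is not computationally efficient, which leaves the question of whether this rate is attainable in polynomial time.

Partial answers are known. Trees are treated in [3, 9]. For general graphs of bounded width, efficient methods recover the graph or its individual coefficients [4, 15, 25]. Adding up coefficient errors of size $(\log n/N)^{1/2}$ gives TV error $\varepsilon$ only when $N$ has order $p^2\log n/\varepsilon^2$. Pseudolikelihood has sharper guarantees under functional inequalities that express rapid mixing [1, 16]. The closest work is that of Daskalakis, Kandiros and Yao [8], who analyze pseudolikelihood under a modified log-Sobolev inequality and under bounded width, and obtain optimal or nearly optimal sample sizes in a number of settings. To our knowledge, the optimal order was not known to be attainable efficiently over all Ising models of bounded width, or even over all such models on a given graph of bounded degree.

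The obstacle appears already in a ferromagnet at low temperature. An external field of size $1/n$ changes the relative weight of its two phases by a constant factor. With $N$ of order $n$, each estimated field has an error of order $n^{-1/2}$, which is far larger. An optimal estimator therefore needs its errors at different sites to cancel, although the sites themselves are strongly dependent.

We obtain this cancellation from an idea of Kaiser, Lahiri and Nordman [13]. To test goodness of fit, they use randomized residuals on a *conclique*, a set of mutually nonneighboring sites. These residuals are exactly independent and uniform, whatever the strength of dependence in the field. We make the conclique itself random, so that the principle applies even when all sites are neighbors, and use it to control estimation error. The result is a polynomial-time estimator of the form (1.1) that needs $e^{O(\lambda)}(p/\varepsilon^2+d^2)$ observations.

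Section 2 introduces random concliques and their residuals, and Section 3 defines the estimator. Section 4 states the risk bound, a matching lower bound and a hardness result for unrestricted width. Section 5 treats particular models, and Section 6 discusses what remains open. Proofs are collected in Section 7.

## 2. Residuals from random concliques

Throughout, $C$ denotes a quantity bounded by $e^{K\lambda}$ for some $K$ depending only on $t$. Its value may change between occurrences, and $c$ denotes the reciprocal of such a quantity.

### 2.1. Random concliques

The concliques of [13] extend the coding sets of Besag [2]. They are most useful when a few of them cover all sites.

**Example 2.1 (Nearest neighbors).** On a square lattice with four nearest neighbors, the two checkerboard colors are concliques that cover the sites.

**Example 2.2 (All pairs).** If nothing is known about the graph of an Ising model, $\mathcal S$ contains all singletons and pairs. Every conclique is then a single site.

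To handle both examples, we use the auxiliary variables of Edwards and Sokal [11]. Given $X\sim\mu_\theta$, delete each $S\in\mathcal S$ independently with probability $\exp(-|\theta_S|-\theta_SX_S)$. Let $\omega$ be the family of remaining sets. The *random conclique* $\mathcal C$ consists of the sites that belong to no member of $\omega$. Let $\mathcal F$ be generated by $\omega$ and $(X_j)_{j\notin\mathcal C}$.

**Theorem 2.1.** *Let $\theta\in\Theta_\lambda$. Given $\mathcal F$, the variables $(X_i)_{i\in\mathcal C}$ are independent and uniform on $\{-1,1\}$. For every site $i$ and every set of sites $T$,*

$$
P(i\in\mathcal C\mid X)=e^{-\|\boldsymbol\theta_i\|_1-X_ih_i(X)},\qquad P(T\subset\mathcal C)\ge e^{-2\lambda|T|}.
$$

This is an elementary property of the coupling in [11]. Hidden uniform coordinates, obtained from a different decomposition, are used in [5] to transfer noise sensitivity bounds.

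### 2.2. Defining screened residuals

Define

$$
r_i(x)=x_ie^{-x_ih_i(x)}=e^{\|\boldsymbol\theta_i\|_1}\,E\big[X_i\mathbb I(i\in\mathcal C)\mid X=x\big]. \tag{2.1}
$$

The first expression is the residual underlying the interaction screening method of Vuffray, Misra, Lokhov and Chertkov [25]. The second identifies it as a conditional average of conclique variables. The concliques yield two inequalities.

**Proposition 2.2.** *Let $\theta\in\Theta_\lambda$, with expectations taken under $\mu_\theta$.*

*(a) For each $i$, let $f_i$ be a polynomial of degree at most $t-1$ that does not involve $x_i$. Then $W=\sum_ir_if_i$ satisfies*

$$
EW=0,\qquad EW^2\le te^{2\lambda}\sum_iEf_i^2 .
$$

*(b) Let $f=\sum_{T\in\mathcal T}a_Tx_T$, where each $T\in\mathcal T$ has at most $t-1$ elements. Then $\|a\|_1^2\le C|\mathcal T|\,Ef^2$.*

Part (a) says that residuals add as if they were uncorrelated. Related bounds for pseudolikelihood scores appear in [6, 7, 12]. Part (b) allows a regression fitted under $\mu_\theta$ to be evaluated at any configuration, however unlikely.

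## 3. Methodology: A one-step estimator

### 3.1. General setting

The estimator is given $\mathcal S$, $\lambda$ and $N$ independent observations. Form four disjoint batches of $m=\lfloor N/4\rfloor$ observations, and write $\mathbb P_j$ for the average over batch $j$. For $a\in\mathbb R^{d_i}$, the screening loss of [25] is

$$
\ell_i(a;x)=\exp\{-x_i\,a\cdot\phi_i(x)\}.
$$

### 3.2. Pilot estimates

For $j=1,2$ and each site $i$, let $a_{ij}$ minimize $\mathbb P_j\ell_i(a)$ over $\|a\|_1\le\lambda+1$, to within $m^{-2}$ in objective value. These are smooth convex problems.

### 3.3. Correction and assembly

We take one Newton step, in the manner of Le Cam's one-step estimator (see [24], Section 5.7):

$$
J_i=\mathbb P_3\big[\ell_i(a_{i2})\phi_i\phi_i^{\top}\big],\qquad 
b_i=a_{i1}+J_i^{-1}\,\mathbb P_4\big[x_i\ell_i(a_{i1})\phi_i\big]. \tag{3.1}
$$

Let $\hat\theta_S$ be the $S$-coordinate of $b_{\min S}$. If some $J_i$ is singular, or some $|\hat\theta_S|$ exceeds $m$, set $\hat\theta=0$ instead.

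The choice of loss matters. By (1.2),

$$
E\big[X_i\ell_i(a)\phi_i\big]=-E\big[\operatorname{sech}(h_i)\sinh\{(a-\boldsymbol\theta_i)\cdot\phi_i\}\,\phi_i\big]. \tag{3.2}
$$

This is an odd function of $a-\boldsymbol\theta_i$, so its expansion has no quadratic term. Together with the use of separate batches, this keeps the bias small enough to be summed over all sites.

## 4. Risk bounds

### 4.1. Results for bounded width

We use two conditions, in which $K=K(t)$ is a sufficiently large constant.

*Condition* (C.1): The observations are independent with law $\mu_\theta$, where $\theta\in\Theta_\lambda$.

*Condition* (C.2): $N\ge e^{K\lambda}\max(p,d^2)$.

Under (C.2), projected gradient descent and matrix inversion compute $\hat\theta$ in a number of operations polynomial in $N$. No partition function is evaluated and no Markov chain is run.

**Theorem 4.1.** *Under* (C.1) *and* (C.2),

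$$
E\,\mathrm{KL}(\mu_\theta\,\|\,\mu_{\hat\theta})\le e^{K\lambda}\,\frac pN .
$$

*More generally, let $\nu$ be any fixed distribution on $\{-1,1\}^n$, and let $\hat\nu\propto\nu\, e^{H_{\hat\theta}-H_\theta}$. Then $E\,\mathrm{KL}(\nu\|\hat\nu)$ satisfies the same bound.*

For example, the fitted model remains accurate after conditioning on any fixed nonempty event, including one too rare to occur in the data.

The next result adapts the lower bound of [10] to bounded width and to interactions of any order.

**Theorem 4.2.** *There is $c_t>0$, depending only on $t$, such that for $N\ge\max(p,d^2)$ every estimator $\hat\mu$ satisfies*

$$
\sup_{\theta\in\Theta_1}E\,\mathrm{TV}(\mu_\theta,\hat\mu)\ge c_t(p/N)^{1/2}.
$$

Pinsker's inequality, $\mathrm{TV}^2\le\mathrm{KL}/2$, combines the two theorems.

**Corollary 4.3.** *For fixed $t$ and $\lambda$, under* (C.2), *the minimax risk over $\Theta_\lambda$ has order $(p/N)^{1/2}$ in total variation and $p/N$ in Kullback–Leibler divergence. Both orders are attained in polynomial time by $\mu_{\hat\theta}$.*

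### 4.2. A result for unrestricted width

The statistical rate in [10] involves no bound on the width. We show that efficient estimation needs some such restriction, assuming the symmetric external Diffie–Hellman (SXDH) hypothesis of pairing-based cryptography.

*Condition* (C.3): One can efficiently generate cyclic groups $G_1,G_2,G_T$ of exponentially large prime order $q$, with generators $g_1,g_2$ of $G_1,G_2$. Elements have unique, efficiently recognizable encodings. The group operations and a nondegenerate bilinear map $G_1\times G_2\to G_T$ are efficiently computable. For $j=1,2$, no randomized polynomial-time algorithm distinguishes $(g_j^\alpha,g_j^\beta,g_j^{\alpha\beta})$ from $(g_j^\alpha,g_j^\beta,g_j^\gamma)$ with nonnegligible advantage, where $\alpha,\beta,\gamma$ are independent and uniform in $\mathbb F_q$.

**Theorem 4.4.** *Assume* (C.3). *There is an absolute constant $D$ for which no randomized polynomial-time algorithm does the following. Given $\mathcal S$ and polynomially many observations from any Ising model with $d\le D$ and width at most $Dn$, it outputs a polynomial-time computable function $\hat H$ such that $\hat\mu\propto e^{\hat H}$ satisfies $E\,\mathrm{TV}(\mu_\theta,\hat\mu)\le1/20$.*

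Under (C.3), then, the factor $e^{K\lambda}$ cannot be replaced by a polynomial in $\lambda$ for any efficient estimator of this kind. Earlier hardness results concern other distribution classes [14], estimation from sufficient statistics alone [17], or the generation of new samples [21].

## 5. Applications to particular models

In this section $\lambda$ and $t$ are fixed, $0<\varepsilon<1$, and the goal is expected TV error at most $\varepsilon$.

### 5.1. Ising models

**Example 2.1 (Continued).** On a lattice, or any given graph of bounded degree, $p$ has order $n$ and $d$ is bounded. Hence $O(n/\varepsilon^2)$ observations suffice at every fixed temperature, for couplings of either sign. The same holds for higher-order models with bounded $d$. For Ising models with fields on a regular graph of any degree, $d^2\le2p$, so $O(p/\varepsilon^2)$ observations suffice.

**Example 2.2 (Continued).** Here $p=n(n+1)/2$ and $d=n$. Every Ising model of bounded width can therefore be estimated from $O(n^2/\varepsilon^2)$ observations, with no knowledge of its graph.

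**Example 5.1 (An unknown sparse graph).** Suppose that all nonzero couplings have magnitude at least a fixed $\alpha>0$, so that degrees are at most $\lambda/\alpha$. The algorithm of Klivans and Meka [15] recovers the graph in polynomial time, with probability $1-\eta$, from $O(\log(n/\eta))$ observations. Take $\eta=\varepsilon/2$ and apply (3.1) to fresh data on the recovered graph. The total sample size is $O(n/\varepsilon^2)$.

### 5.2. Other finite alphabets

Let $Y$ take values in $\mathcal A^n$, with energy $\sum_{S\in\mathcal S}F_S((y_i)_{i\in S})$ and $\max_i\sum_{S\ni i}\|F_S\|_\infty\le\lambda$. Fix a surjection $\pi:\{-1,1\}^k\to\mathcal A$ with right inverse $\sigma$, and replace each $Y_i$ by an independent uniform preimage.

The resulting binary field has the original energy, composed with $\pi$, minus $\sum_i\log|\pi^{-1}(y_i)|$. Its order is at most $kt$, its width is at most $2^{kt}(\lambda+k)$, and $p$ and $d$ grow by a factor of at most $2^{kt}$. Estimate it by (3.1), and return the energy

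$$
H_{\hat\theta}(\sigma y)+\sum_i\log|\pi^{-1}(y_i)|.
$$

This has the original interaction structure. Theorem 4.1, with $\nu$ the law of $\sigma Y$, shows that its Kullback–Leibler risk is $O(p/N)$ once $N$ exceeds a constant multiple of $\max(p,d^2)$. The constants now depend also on $|\mathcal A|$.

## 6. Conclusions

Estimates computed one site at a time can recover the joint distribution at the minimax rate, even when the field has many phases. Their errors are driven by residuals, and concliques show that those residuals are nearly orthogonal at any temperature.

Three limitations remain. First, (C.2) includes the requirement that $N$ exceed a multiple of $d^2$, which is familiar from regression with growing dimension [20]. It costs nothing in the examples of Section 5.1. For graphs with a few very large degrees, and for dense models of order three or more, it means that we prove optimality only for $\varepsilon$ of order $p^{1/2}/d$ or smaller. Second, for an unknown graph of bounded degree with arbitrarily weak edges, our bound is $O(n^2/\varepsilon^2)$, and we do not know whether a nearly linear sample size is attainable efficiently. Third, we have not optimized the exponent $K$.

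## 7. Proofs

### 7.1. Proofs of Theorem 2.1 and Proposition 2.2

The joint law of $(X,\omega)$ is proportional to

$$
\prod_{S\notin\omega}e^{-|\theta_S|}\prod_{S\in\omega}\big(e^{\theta_Sx_S}-e^{-|\theta_S|}\big).
$$

This does not involve $x_i$ for $i\in\mathcal C$, which proves the first assertion of Theorem 2.1. The event $T\subset\mathcal C$ occurs exactly when all sets meeting $T$ are deleted. Multiplying their deletion probabilities proves the other two assertions.

For Proposition 2.2(a), put

$$
W^*=\sum_{i\in\mathcal C}e^{\|\boldsymbol\theta_i\|_1}X_if_i(X).
$$

By (2.1), $W=E[W^*\mid X]$. Given $\mathcal F$, the monomials $X_T$ with $T\subset\mathcal C$ are orthonormal. The $i$th summand involves only those with $i\in T$ and $|T|\le t$. Thus $W^*$ has no constant term, and each monomial occurs in at most $t$ summands. It follows that $E[W^*\mid\mathcal F]=0$ and, by the Cauchy–Schwarz inequality,

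$$
E[(W^*)^2\mid\mathcal F]\le te^{2\lambda}\sum_iE[f_i^2\mid\mathcal F].
$$

Jensen's inequality gives (a).

For (b), on the event $T\subset\mathcal C$ the conditional coefficient of $X_T$ in $f$ is

$$
F_T=\sum_{U\in\mathcal T:\,U\cap\mathcal C=T}a_UX_{U\setminus T}.
$$

Put $\beta_T=E[F_T\mid T\subset\mathcal C]$ for $T\in\mathcal T$. The inequalities of Bessel and Jensen give

$$
Ef^2\ge\sum_{T\in\mathcal T}E\big[\mathbb I(T\subset\mathcal C)F_T^2\big]\ge e^{-2\lambda t}\|\beta\|_2^2 .
$$

We have $\beta=(I+\Gamma)a$, where $|\Gamma_{TU}|\le1$ and $\Gamma_{TU}=0$ unless $T\subsetneq U$. Hence $\Gamma^t=0$, and the $\ell_1$ operator norm of $\Gamma$ is at most $2^t$. Inverting by a finite geometric series,

$$
\|a\|_1\le t2^{t^2}\|\beta\|_1\le t2^{t^2}|\mathcal T|^{1/2}\|\beta\|_2 . \qquad\square
$$

### 7.2. Expansion of the pilot estimates

Write $\mu=\mu_\theta$, and let $\|\cdot\|$ denote the Euclidean or operator norm. Assume $m\ge C_0\max(p,d^2)$. The constant $C_0=e^{O(\lambda)}$ is chosen last, and no other constant depends on it. Note that $n\le\sum_id_i\le tp$.

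Fix a site $i$, and omit it from the notation except in $d_i$, $x_i$ and $\boldsymbol\theta_i$. Put

$$
w=e^{-x_ih},\qquad V=E[w\phi\phi^\top],\qquad \psi=V^{-1/2}\phi .
$$

Then $r=x_iw$ and $e^{-\lambda}\le w\le e^\lambda$. By Proposition 2.2(b), $V$ is invertible and the first bound below holds. The other two follow by duality:

$$
\|V^{-1/2}u\|_1\le Cd_i^{1/2}\|u\|,\qquad \|V^{-1/2}s\|\le Cd_i^{1/2}\|s\|_\infty,\qquad \sup_x\|\psi(x)\|^2\le Cd_i . \tag{7.1}
$$

Since $E[w\psi\psi^\top]=I$, every vector $u$ and scalar function $F$ satisfy

$$
E(u\cdot\psi)^2\le C\|u\|^2,\qquad \|E[F\psi]\|^2\le C\,EF^2 . \tag{7.2}
$$

Define $\xi_j=\mathbb P_j[r\psi]$, $A_j=\mathbb P_j[w\psi\psi^\top]$ and

$$
Q_j(u)=\mathbb P_j\big[r\,(e^{-x_iu\cdot\psi}-1+x_iu\cdot\psi)\,\psi\big].
$$

Then $E\xi_j=0$, $EA_j=I$ and

$$
\mathbb P_j\big[re^{-x_iu\cdot\psi}\psi\big]=\xi_j-A_ju+Q_j(u). \tag{7.3}
$$

For fixed $x$, the variable $\xi_j\cdot\psi(x)$ is an average of $m$ independent centered terms. Each has variance and absolute value at most $Cd_i$. Since $d_i\le m$, Bernstein's inequality gives

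$$
E|\xi_j\cdot\psi(x)|^k\le C(d_i/m)^{k/2},\qquad 1\le k\le6. \tag{7.4}
$$

Let $\kappa=e^{-O(\lambda)}$ be a small constant, fixed in the proof of Lemma 7.2. Define

$$
\mathcal G_{ij}=\{\|A_j-I\|\le1/4,\ \|\xi_j\|\le\kappa d_i^{-1/2}\},\qquad \mathcal G=\bigcap_{i\le n,\ j\le4}\mathcal G_{ij}.
$$

**Lemma 7.1.** *If $C_0$ is large enough, then $P(\mathcal G^c)\le m^{-2}$.*

*Proof.* Consider an average of $m$ independent positive semidefinite $d_i\times d_i$ matrices, each with mean $I$ and norm at most $L$. By the matrix Chernoff bound [22], it differs from $I$ by more than $1/4$ with probability at most $2d_ie^{-m/(48L)}$. By (7.1), this applies to $A_j$ with $L=Cd_i$.

For a unit vector $u$, the variable $r\,u\cdot\psi$ has variance at most $C$ and absolute value at most $Cd_i^{1/2}$. Bernstein's inequality on a $1/2$-net of the sphere gives

$$
P(\|\xi_j\|>\kappa d_i^{-1/2})\le5^{d_i}\exp(-c\kappa^2m/d_i).
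$$

Finally, $d_i\le m^{1/2}$, $m/d_i\ge(C_0m)^{1/2}$ and $n\le m$. A union bound completes the proof. $\square$

For $j=1,2$, put

$$
\delta_j=V^{1/2}(a_{ij}-\boldsymbol\theta_i),\qquad g_j=\delta_j\cdot\psi,\qquad R_j=\delta_j-\xi_j .
$$

The constraint in Section 3.2 ensures that $|g_j(x)|\le2\lambda+1$ for all $x$.

**Lemma 7.2.** *For $j=1,2$,*

$$
E\big[\|R_j\|^2;\mathcal G_{ij}\big]\le\frac Cm,\qquad \sup_xE\big[g_j(x)^2;\mathcal G_{ij}\big]\le\frac{Cd_i}m, \tag{7.5}
$$

$$
E\big[\|g_j^2\|_{L^2(\mu)};\mathcal G_{ij}\big]\le\frac{C}{m^{1/2}},\qquad E\big[\|g_j^3\|_{L^2(\mu)};\mathcal G_{ij}\big]\le\frac{Cd_i^{1/2}}m . \tag{7.6}
$$

*Proof.* Omit $j$ and work on $\mathcal G_{ij}$. The objective is $u\mapsto\mathbb P[we^{-x_iu\cdot\psi}]$ on the convex set where $\|\boldsymbol\theta_i+V^{-1/2}u\|_1\le\lambda+1$. On that set its Hessian is at least $e^{-2\lambda-1}A\succeq cI$. Its gradient at $0$ is $-\xi$. The exact minimizer $u^*$ therefore satisfies

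$$
\|u^*\|\le C\|\xi\|\le C\kappa d_i^{-1/2},\qquad \|\delta-u^*\|\le C/m .
$$

In particular, $\|R\|\le Cd_i^{-1/2}$.

For small $\kappa$, (7.1) gives $\|V^{-1/2}u^*\|_1<1$. Thus $u^*$ is an interior point, and (7.3) vanishes there. With $R^*=u^*-\xi$, this reads

$$
R^*=-(A-I)\xi-(A-I)R^*+Q(u^*).
$$

By the Cauchy–Schwarz inequality, $A\preceq2I$ and (7.1),

$$
\|Q(u^*)\|\le C\{\mathbb P(u^*\cdot\psi)^4\}^{1/2}\le C\{\mathbb P(\xi\cdot\psi)^4\}^{1/2}+Cd_i^{1/2}\|R^*\|^2 .
$$

Since $d_i^{1/2}\|R^*\|\le C\kappa$, we can fix $\kappa$ so that the last term is at most $\|R^*\|/4$. Hence

$$
\|R\|\le2\|(A-I)\xi\|+C\{\mathbb P(\xi\cdot\psi)^4\}^{1/2}+C/m . \tag{7.7}
$$

We bound the second moments on the right without restricting to $\mathcal G_{ij}$.

Let $B_k$ and $z_k$ be the values of $w\psi\psi^\top-I$ and $r\psi$ at observation $k$. Both are centered, and $(A-I)\xi=m^{-2}\sum_{k,l}B_kz_l$. By (7.1) and (7.2), $E\|B_1u\|^2\le Cd_i\|u\|^2$ for fixed $u$, so $E\|B_1z_2\|^2\le Cd_i^2$. Two off-diagonal terms are orthogonal unless they involve the same pair of indices. Their sum thus has second moment at most $Cm^2d_i^2$.

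On the diagonal, $\|B_1z_1\|^2\le Cd_i^3$, and (7.2) gives

$$
\|EB_1z_1\|^2=\big\|E[wr\|\psi\|^2\psi]\big\|^2\le Cd_i^2 .
$$

The diagonal sum has second moment at most $C(md_i^3+m^2d_i^2)$. Therefore $E\|(A-I)\xi\|^2\le Cd_i^2/m^2$.

When $\xi\cdot\psi$ is evaluated at an observation in the batch, that observation's own contribution to $\xi$ accounts for at most $Cd_i/m$. The bound (7.4) applies conditionally to the other $m-1$ contributions. Hence $E\,\mathbb P(\xi\cdot\psi)^4\le Cd_i^2/m^2$. Because $d_i^2\le m$, (7.7) proves the first bound in (7.5). The second follows from $g=\xi\cdot\psi+R\cdot\psi$, (7.1) and (7.4).

For $k=2,3$, we have on $\mathcal G_{ij}$ that

$$
\|(R\cdot\psi)^k\|_{L^2(\mu)}\le Cd_i^{(k-1)/2}\|R\|^k\le Cd_i^{1/2}\|R\|^2 .
$$

Together with (7.4) and (7.5), this gives

$$
E\big[\|g^k\|_{L^2(\mu)};\mathcal G_{ij}\big]\le C(d_i/m)^{k/2}+Cd_i^{1/2}/m .
$$

Using $d_i^2\le m$ once more yields (7.6). $\square$

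### 7.3. Proof of Theorem 4.1

*Step 1: The error at one site.* Put

$$
M=V^{-1/2}J_iV^{-1/2}=\mathbb P_3[we^{-x_ig_2}\psi\psi^\top].
$$

Since $M\succeq cA_3$, we have $\|M^{-1}\|\le C$ on $\mathcal G_{i3}$. On that event, (3.1) and (7.3) show that $e_i=V^{1/2}(b_i-\boldsymbol\theta_i)$ satisfies

$$
\begin{aligned}
e_i&=\delta_1+M^{-1}\{\xi_4-A_4\delta_1+Q_4(\delta_1)\}\\
&=M^{-1}\xi_4+(I-M^{-1}A_4)\xi_1+M^{-1}Z_i,
\end{aligned} \tag{7.8}
$$

where $Z_i=(M-A_4)R_1+Q_4(\delta_1)$. We claim that

$$
E\big[\|Z_i\|;\mathcal G_{i1}\cap\mathcal G_{i2}\big]\le Cd_i^{1/2}/m . \tag{7.9}
$$

Fix a vector $u$. Given batch 2, both $Mu$ and $A_4u$ have total variance at most $C(d_i/m)\|u\|^2$, by (7.1) and (7.2). Their conditional means differ by

$$
\int w(e^{-x_ig_2}-1)(u\cdot\psi)\psi\,d\mu .
$$

By (7.2), the squared norm of this vector is at most $C\int g_2^2(u\cdot\psi)^2d\mu$. Averaging over batch 2 with the second bound in (7.5) gives

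$$
E\big[\|(M-A_4)u\|^2;\mathcal G_{i2}\big]\le C(d_i/m)\|u\|^2 .
$$

The vector $R_1$ and the event $\mathcal G_{i1}$ depend only on batch 1. We may therefore take $u=R_1$ and apply the first bound in (7.5). This proves (7.9) for the first term of $Z_i$.

Given batch 1, the mean of $Q_4(\delta_1)$ is, by (3.2),

$$
\int\operatorname{sech}(h)(g_1-\sinh g_1)\psi\,d\mu .
$$

Its norm is at most $C\|g_1^3\|_{L^2(\mu)}$. The conditional total variance of $Q_4(\delta_1)$ is at most $C(d_i/m)\|g_1^2\|_{L^2(\mu)}^2$. Now (7.6) completes the proof of (7.9).

*Step 2: The error in the energy.* Restore the site indices. On $\mathcal G$, boundedness of $g_{i1}$, (7.1) and (7.3) give $\|e_i\|\le Cd_i^{1/2}$. Hence $\|b_i\|_1\le\lambda+Cd_i\le m$, and the default value $\hat\theta=0$ is not used.

Let $s_i(x)\in\mathbb R^{d_i}$ have $S$-coordinate $x_S\,\mathbb I(\min S=i)$, and let $v_i(x)=V_i^{-1/2}s_i(x)$. By (7.1), $\|v_i(x)\|\le Cd_i^{1/2}$ for every $x$. On $\mathcal G$,

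$$
\Delta(x):=H_{\hat\theta}(x)-H_\theta(x)=\sum_iv_i(x)\cdot e_i .
$$

Define $D_i=M_i^{-1}$ on $\mathcal G_{i3}$ and $D_i'=I-M_i^{-1}A_{i4}$ on $\mathcal G_{i3}\cap\mathcal G_{i4}$, and set each to zero elsewhere. Both have norm at most $C$. The matrices $D_i$ depend only on batches 2 and 3, and the $D_i'$ only on batches 2, 3 and 4. Put

$$
L(x)=\sum_iv_i(x)\cdot\big(D_i\xi_{i4}+D_i'\xi_{i1}\big).
$$

By (7.8) and (7.9),

$$
E\Big[\sup_x|\Delta(x)-L(x)|;\ \mathcal G\Big]\le C\sum_i\frac{d_i}m\le\frac{Cp}m . \tag{7.10}
$$

*Step 3: Cancellation across sites.* Let $u_i$ be fixed vectors with $\|u_i\|\le Cd_i^{1/2}$. Then

$$
\sum_iu_i\cdot\xi_{ij}=\mathbb P_jW,\qquad W=\sum_ir_i\,(u_i\cdot\psi_i).
$$

Proposition 2.2(a) and (7.2) give $EW=0$ and $EW^2\le Cp$. By (7.1), $|W|\le Cp\le m$. Since $e^y\le1+y+y^2$ for $|y|\le1$,

$$
E\exp(\mathbb P_jW)\le(1+Cp/m^2)^m\le e^{Cp/m}.
$$

Apply this first to batch 1, conditionally on batches 2–4, with $u_i=(D_i')^\top v_i(x)$. Then apply it to batch 4, conditionally on batches 2 and 3, with $u_i=D_i^\top v_i(x)$. We obtain

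$$
EL(x)=0,\qquad Ee^{L(x)}\le e^{Cp/m}\qquad\text{for every }x. \tag{7.11}
$$

*Step 4: The risk.* Define $\Psi(f)=\log\int e^fd\nu-\int f\,d\nu$. Then $\mathrm{KL}(\nu\|\hat\nu)=\Psi(\Delta)$. Moreover, $\Psi\ge0$ and $|\Psi(f)-\Psi(f')|\le2\|f-f'\|_\infty$.

Jensen's inequality and (7.11) give $E\Psi(L)\le Cp/m$. The definition of $\hat\theta$ ensures that $\|\Delta\|_\infty\le p(m+\lambda)\le2pm$ always. By (7.10) and Lemma 7.1,

$$
E\Psi(\Delta)\le E\Psi(L)+2E\big[\|\Delta-L\|_\infty;\mathcal G\big]+4pm\,P(\mathcal G^c)\le\frac{Cp}m .
$$

Taking $\nu=\mu_\theta$ gives $\hat\nu=\mu_{\hat\theta}$, which completes the proof. $\square$

### 7.4. Proof of Theorem 4.2

In this proof, constants depend only on $t$. Choose a subfamily $\mathcal S'$ of $p'\ge p/t$ sets of equal size, and put $\gamma=1/(2N^{1/2})$. For $\sigma\in\{-1,1\}^{\mathcal S'}$, let $\theta^\sigma$ equal $\gamma\sigma$ on $\mathcal S'$ and zero elsewhere. These parameters have width at most $\gamma d\le1/2$, and their Euclidean distances are at most $1$. We first show that any two distinct ones satisfy

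$$
\mathrm{TV}(\mu_\theta,\mu_{\theta'})\ge c\|\theta-\theta'\| . \tag{7.12}
$$

Let $f=\log(\mu_{\theta'}/\mu_\theta)$. Under $\mu_\theta$,

$$
\mathrm{TV}(\mu_\theta,\mu_{\theta'})=\tfrac12E|e^f-1|\ge\tfrac14E\min(1,|f|).
$$

Given $\mathcal F$, the function $f$ is a polynomial of degree at most $t$ in independent uniform signs. No member of $\mathcal S'$ contains another, so

$$
E[f^2\mid\mathcal F]\ge\tau:=\sum_{S\in\mathcal S',\,S\subset\mathcal C}(\theta_S-\theta_S')^2 .
$$

Bonami's inequality $Ef^4\le9^t(Ef^2)^2$ holds for such polynomials [19]. The Paley–Zygmund inequality then gives $P(|f|\ge\tau^{1/2}/2\mid\mathcal F)\ge c$. Since $\tau\le\|\theta-\theta'\|^2\le1$, the TV distance is at least

$$
cE\tau^{1/2}\ge cE\tau/\|\theta-\theta'\|.
$$

Theorem 2.1 gives $E\tau\ge e^{-2t}\|\theta-\theta'\|^2$, which proves (7.12).

If $\sigma$ and $\sigma'$ differ in one coordinate, Hoeffding's lemma bounds the Kullback–Leibler divergence between their models by $2\gamma^2=1/(2N)$. The laws of $N$ observations are then within $1/2$ in total variation. As in Assouad's lemma [23], when $\sigma$ is uniform, any estimator $\hat\sigma$ errs in each coordinate with probability at least $1/4$.

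Given $\hat\mu$, choose $\hat\sigma$ so that its model is closest to $\hat\mu$ in total variation. Let $e\le p'$ be its number of errors. The triangle inequality and (7.12) give

$$
2E\,\mathrm{TV}(\mu_{\theta^\sigma},\hat\mu)\ge c\gamma\,Ee^{1/2}\ge c\gamma\,\frac{Ee}{(p')^{1/2}}\ge\frac c4\gamma\,(p')^{1/2}. \qquad\square
$$

### 7.5. Proof of Theorem 4.4

We construct a set whose members can be recognized but whose size is hidden, even from someone who sees samples from it. An estimated energy would reveal that size. Hiding the dimension of a subspace in the exponent is a standard use of the Diffie–Hellman assumption (cf. [18]).

*Step 1: A set of hidden size.* Choose uniformly a line $\Pi_1$ inside a plane $\Pi_2$, both subspaces of $\mathbb F_q^3$. For $1\le a\le b\le2$, experiment $(a,b)$ reveals the following, with exponentials taken entrywise:

- $g_2^B$, where the two rows of the matrix $B$ are independent and uniform in $\Pi_b^\perp$;
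- polynomially many vectors $g_1^u$, with the $u$ independent and uniform in $\Pi_a$.

Experiments $(1,2)$ and $(2,2)$ are computationally indistinguishable. To see this, take a challenge $(g_1^\alpha,g_1^\beta,g_1^\gamma)$. Choose $\Pi_2$, a uniform basis $y_1,y_2$ of it, and $B$. In the exponent, form independent uniform linear combinations of $y_1+\alpha y_2$ and $\beta y_1+\gamma y_2$. These two vectors span a uniform line in $\Pi_2$ if $\gamma=\alpha\beta$, and span $\Pi_2$ otherwise.

The same argument in $G_2$, applied to the rows of $B$ within the plane $\Pi_1^\perp$, shows that $(1,2)$ and $(1,1)$ are indistinguishable. Hence so are $(1,1)$ and $(2,2)$.

In experiment $(k,k)$, we have $\ker B=\Pi_k$ with probability $1-O(1/q)$. The set $\Omega=\{g_1^u:Bu=0\}$ then has $q^k$ elements, and the revealed vectors are uniform in it. Membership in $\Omega$ can be tested from $g_2^B$ by using the bilinear map.

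*Step 2: An Ising model.* Build a polynomial-size circuit of NAND gates, with bounded fan-out, whose input is a bit $s$ and a string $z$. It accepts if $s=0$ and $z$ is the zero string, or if $s=1$ and $z$ encodes a member of $\Omega$. Introduce one $\{0,1\}$ variable for each input and each gate, and let $n$ be their number.

A gate with inputs $y,y'$ and output $o$ is given the usual quadratic penalty

$$
yy'+2(y+y')o-2(y+y')-3o+3 .
$$

This is zero if the gate is correct and at least one otherwise. Let $\mathrm{Pen}(x)$ be the sum of these penalties plus one minus the circuit's output variable, and define

$$
H(x)=-n\,\mathrm{Pen}(x)-s\,k\log q .
$$

In $\pm1$ variables, this is an Ising model with bounded $d$ and width $O(n)$. Its family $\mathcal S$, consisting of all singletons and the pairs within gates, can be constructed without knowing $k$.

The model is within $(2/e)^n$ in total variation of the following law $\mu^*$. It puts mass $1/2$ on the unique accepting configuration $x^\circ$ with $s=0$, and spreads mass $1/2$ uniformly over the $q^k$ accepting configurations with $s=1$. A fair coin and the revealed vectors produce samples from $\mu^*$, again without knowledge of $k$.

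*Step 3: Recovering $k$.* Run the supposed algorithm on these samples. Only polynomially many are used, so its output satisfies $E\,\mathrm{TV}(\mu^*,\hat\mu)\le1/20+o(1)$.

The set on which $\hat\mu/\mu^*\notin[1/2,3/2]$ has $\mu^*$-mass at most $4\,\mathrm{TV}(\mu^*,\hat\mu)$. Draw a fresh accepting configuration $x$ with $s=1$. With probability at least $1-8/20-o(1)$, neither $x^\circ$ nor $x$ lies in that set. In this case

$$
\big|\hat H(x^\circ)-\hat H(x)-k\log q\big|\le\log3 .
$$

Comparing $\hat H(x^\circ)-\hat H(x)$ with $\tfrac32\log q$ therefore identifies $k$ with probability at least $3/5-o(1)$ in each of the two experiments. This contradicts Step 1. $\square$
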